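# The energy-critical nonlinear Schrödinger equation on products with an arbitrary compact surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove large-data global well-posedness in $H^1$ for the defocusing energy-critical NLS on $\mathbb T^2\times M$, $\mathbb R\times\mathbb T\times M$, $\mathbb R^2\times M$ and $\mathbb R\times M$, where $M$ is any compact surface, with or without boundary. Nothing is assumed about the spectrum or the geodesic flow of $M$.

## 1. Introduction

Let $M$ be a closed connected smooth surface with a Lipschitz Riemannian metric, and let
$$B\in\{\mathbb R,\ \mathbb R^2,\ \mathbb R\times\mathbb T,\ \mathbb T^2\},\qquad \mathbb T=\mathbb R/2\pi\mathbb Z.$$
Put $X=B\times M$, $n=\dim B$, $d=n+2$ and $p=1+4/n$. We study
$$i\partial_tu+\Delta u=F(u):=|u|^{p-1}u,\qquad u(0)=u_0\in H^1(X).\tag{1.1}$$
This is the energy-critical equation: quintic for $d=3$ and cubic for $d=4$. Its energy is $\int\frac12|\nabla u|^2+\frac1{p+1}|u|^{p+1}$.

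**Previous results.** The problem on $\mathbb R^3$ and $\mathbb R^4$ was solved in [CKSTT, RV]. When there is a compact factor, the known results in $H^1$ use explicit spectral information.

* In flat geometries, following the small-data theorem of Herr–Tataru–Tzvetkov [HTT], large data were treated on $\mathbb T^3$ and $\mathbb R\times\mathbb T^3$ [IP], $\mathbb R\times\mathbb T^2$ [HP], $\mathbb R^2\times\mathbb T^2$ [Z], $\mathbb T^4$ [Y] and $\mathbb T^d$ [Kw].
* In curved geometries, small data were treated on Zoll 3-manifolds [H], $\mathbb T\times\mathbb S^2$ [HS] and $\mathbb R\times\mathbb S^3$ [DZZ]. The last paper also indicates how to handle $\mathbb R\times\mathbb S^2$. Large data were treated on $\mathbb S^3$ [PTW].
* For general metrics, the local theory of [BGT] and the small-data theory on products of [TV] need more regularity than the energy controls.

Deng, Zhang and Zhao [DZZ, §1] list the cubic equation on $\mathbb R^m\times\mathbb T^{2-m}\times\mathbb S^2$, $m=0,1,2$, among the untreated models that "appear to be the most difficult cases". We settle these three cases, for large data and with $\mathbb S^2$ replaced by any surface.

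**Theorem 1.1.** Let $X=B\times M$ be as above.

1. For every $u_0\in H^1(X)$, (1.1) has a solution $u\in C(\mathbb R;H^1)$, unique in the class $\mathcal X$ defined in §4. It conserves mass and energy. The map $(t,u_0)\mapsto u(t)$ is continuous from $\mathbb R\times H^1$ to $H^1$.
2. If $u_0\in H^2$, then $u\in C(\mathbb R;H^2)$ and $\|u(t)\|_{H^2}\le(2+\|u_0\|_{H^2})^{Ce^{C|t|}}$, where $C=C(X,\|u_0\|_{H^1})$. For smooth metrics, $H^s$ regularity persists for every integer $s\ge2$.
3. If $B\ne\mathbb T^2$, then $u_0\mapsto u$ is locally Lipschitz from $H^1$ to $C([-T,T];H^1)$ for every $T$.

**Corollary 1.2.** Parts 1 and 3 hold when $M$ is a smooth compact surface with boundary, under Dirichlet or Neumann conditions. In particular, the defocusing quintic NLS is globally well-posed in the energy space of every waveguide $\mathbb R\times\Omega$ with $\Omega\subset\mathbb R^2$ smooth and bounded.

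*Proof.* The double of $M$ has a Lipschitz metric. Extend the data oddly or evenly. By uniqueness, the solution keeps this symmetry. ∎

To my knowledge, the large-data result is new for every closed surface that is not flat. I do not claim scattering. The case $B=\mathbb T$ is not covered, because estimate (T1) below is open there [DFGGL].

**Method.** The starting point is the idea of Koh, Lee and Seo [KLS] of using Strichartz norms with different exponents in $x$ and in two variables $y$, and spending regularity only in $y$. Related norms appear in [TV]. With $r=p+1$,
$$\|\nabla F(u)\|_{L^{r'}_{t,x}L^2_y}\lesssim\|u\|^{p-1}_{L^r_{t,x}L^\infty_y}\|\nabla u\|_{L^r_{t,x}L^2_y}.\tag{1.2}$$
The $L^2_y$ norms do not see the flow on $M$. The obstacle at the critical power is that $H^1(M)\not\subset L^\infty(M)$. In §3 we show that this embedding nevertheless holds on average for Schrödinger waves.

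In §4 we handle large data by counting concentration bubbles, in the spirit of [B2]. The Euclidean theorem serves as a black box, as in [IP], and is reached through weak limits, as in [Kw]. The iteration over logarithmically short times follows [HK1].

## 2. Notation and tools

Write $z=(x,y)\in B\times M$, $\Lambda=(1-\Delta)^{1/2}$ and $\|f\|_{H^s}=\|\Lambda^sf\|_2$. By elliptic regularity, this is equivalent to the usual Sobolev norm for $s=1,2$. Set $r=p+1\in\{4,6\}$ and $\nu=(p-1)/2\in\{1,2\}$. Then $H^1\subset L^r$. On a time interval $I$ we use the norms
$$S=L^r_{t,x}L^2_y,\qquad S'=L^{r'}_{t,x}L^2_y,\qquad Z=L^r_{t,x}L^\infty_y.$$
The numbers $N\ge1$ and $K\ge2$ are dyadic, and $\log=\log_2$. All constants may depend on $X$.

A function has *frequency $\le N$* if it lies in the spectral subspace $\{\Lambda\le N\}$. Fix a smooth $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $P_{\le N}=\chi(\Lambda/N)$ and $P_N=P_{\le N}-P_{\le N/2}$. Gaussian heat kernel bounds give (see [CKP, §3])
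$$|P_{\le N}(z,z')|\lesssim_m N^d(1+N\operatorname{dist}(z,z'))^{-m}.\tag{2.1}$$
In particular, $P_{\le N}$ is bounded on the mixed Lebesgue spaces.

If $f$ has frequency $O(N)$, Agmon's inequality in $y$ and Bernstein's inequality in $x$ give
$$\|f(x,\cdot)\|_{L^\infty_y}\lesssim N\|f(x,\cdot)\|_{L^2_y},\qquad\|f\|_\infty\lesssim N^{n/2}\|f\|_{L^2_xL^\infty_y}.\tag{2.2}$$
Since $(r-2)n/2=2$, it follows that
$$\|P_Nu\|_{Z(I)}\lesssim(N^2|I|)^{1/r}\|P_Nu\|_{L^\infty H^1}.\tag{2.3}$$

### Results used

**(T1) Strichartz estimate.** If $\hat g$ is supported in a cube of side $O(K)$ and $|I|\log K\lesssim1$, then
$$\|e^{it\Delta}g\|_{L^r(I\times B)}\lesssim\|g\|_{L^2(B)}.$$
For $\mathbb T^2$ this is [HK1, Theorem 1.2]. For the other bases it holds for $|I|\lesssim1$ with no frequency restriction; see [TT] for $\mathbb R\times\mathbb T$. By Minkowski's inequality it extends to Hilbert-valued $g$.

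**(T2) Inverse Strichartz theorem.** Let $B=\mathbb R^n$ or $\mathbb T^2$. A *bubble of size $L$* is a function $\beta$ with
$$\hat\beta(\xi)=L^{-n/2}1_Q(\xi)\,e^{it_0|\xi|^2-ix_0\cdot\xi},$$
where $Q$ is an axis-parallel box with sides at most $L$. On $\mathbb T^2$ we require $L\ge1$.

For every $\varepsilon>0$ there are $\tau,\kappa>0$ with the following property. Suppose $\|g\|_2\le1$, $\operatorname{supp}\hat g\subset[-2N,2N]^n$, $|I|\log(2N)\le\tau$ and $\|e^{it\Delta}g\|_{L^r(I\times B)}\ge\varepsilon$. Then $|\langle g,\beta\rangle|\ge\kappa$ for some bubble $\beta$.

For $\mathbb R^n$ see [KV, §4.4]. For $\mathbb T^2$ this is the inverse theorem stated in [HK2, §1]; the smooth cutoff used there is a signed average of indicators of boxes. Shrinking $Q$ and $L$, we may assume $Q\subset[-2N,2N]^n$ and $L\le4N$.

**(T3) Fractal restriction** [DZ, Corollary 1.7]. Let $\Sigma$ be a union of lattice unit cubes in an $R$-ball of $\mathbb R^{1+d}$, with $O(s^{d-1})$ cubes in each ball of radius $s\ge1$. If $\hat f$ is supported in the unit ball of $\mathbb R^d$, then
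$$\|e^{it\Delta}f\|_{L^2(\Sigma)}\lesssim_\varepsilon R^{\frac{d-1}{2(d+1)}+\varepsilon}\|f\|_2.$$
For $d\le4$ we may therefore use the bound $R^{1/3}\|f\|_2$.

**(T4) The Euclidean equation** [CKSTT, RV]. Let $d=3,4$ and $q_*=2(d+2)/(d-2)$. Every datum with $\|U(0)\|_{\dot H^1(\mathbb R^d)}\le E$ has a global solution, unique in $C\dot H^1\cap L^{q_*}_{t,z}$ on each interval. It conserves energy, satisfies $\|U\|_{L^{q_*}(\mathbb R^{1+d})}\le C(E)$, and $e^{-it\Delta}U(t)$ converges in $\dot H^1$ as $t\to-\infty$.

### The kernel on the base

Let $\Pi_L=\prod_{i\le n}\chi(|D_{x_i}|/L)$, and let $\Gamma_L(t)$ be the convolution kernel of $e^{it\Delta_x}\Pi_L$. Let $\mathfrak M_{R,L}$ be the $RL^{-2}$-neighbourhood of $\{2\pi b/q:b\in\mathbb Z,\ 1\le q\le R\}$.

**Lemma 2.1.** Let $R,L\ge2$ and $|I|\le1$. Then $|I\cap\mathfrak M_{R,L}|\lesssim R^3L^{-2}$. For $t\notin\mathfrak M_{R,L}$ we have $\|\Gamma_L(t)\|_\infty\lesssim L^nR^{-1/2}$. Moreover
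$$\int_{I\setminus\mathfrak M_{R,L}}\|L^{-n/2}\Gamma_L(t)\|_r^r\,dt\lesssim R^{-1}+|I|\log L.$$

*Proof.* The measure bound is immediate. Let $Lk(t)$ be the supremum of a one-dimensional factor of $\Gamma_L(t)$. On $\mathbb R$, $k\lesssim(1+L^2|t|)^{-1/2}$. On $\mathbb T$, Dirichlet's theorem gives $t/2\pi=b/q+\theta$ with $(b,q)=1$, $q\le L$ and $|\theta|\le1/(qL)$. Weyl's bound [B1, Lemma 3.18] then gives $k\lesssim q^{-1/2}(1+L^2|\theta|)^{-1/2}$. This proves the pointwise bound.

By interpolation with $L^2$, the integrand is bounded by a sum of terms $CL^2k^4$. A factor $\mathbb R$ contributes $O(1/R)$. For a factor $\mathbb T$, each arc contributes $O(q^{-2})$, and only $O(q^{-2}/R)$ if $q\le R$. At most $O(1+D^2|I|)$ arcs with $q\sim D$ meet $I$. Sum over dyadic $D\le L$. ∎

### Function spaces

For right-continuous $u:I\to H^s$ put
$$\|u\|_{Y^s(I)}=\sup_I\|u\|_{H^s}+\sup_{t_0<\dots<t_m}\Big(\sum_j\|e^{-it_j\Delta}u(t_j)-e^{-it_{j-1}\Delta}u(t_{j-1})\|_{H^s}^2\Big)^{1/2}.$$
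This norm is subadditive over consecutive closed intervals.

By [HHK, §2], if $\|u\|_{Y^s}\le1$ then $u=\sum_{m\ge0}u^m$, where $u^m$ is a piecewise free wave with $O(4^m)$ pieces, each of norm $O(2^{-m})$. The pieces inherit any frequency restriction on $u$. We call this the *step decomposition*. Since $\sum_m4^{m/r}2^{-m}<\infty$, every $L^r_t$ estimate for free waves transfers to $Y^s$.

Let $\mathcal DG(t)=\int_{\inf I}^te^{i(t-t')\Delta}G(t')\,dt'$. Testing against piecewise free waves gives
$$\|\mathcal DG\|_{Y^s}\lesssim\sup_{\|v\|_{Y^s}\le1}\Big|\int_I\langle G,v\rangle_{H^s}\,dt\Big|.\tag{2.4}$$

The flow $e^{it\Delta_y}$ preserves $\|f\|_{L^2_y}$ and $\|\nabla f\|_{L^2_y}$. So if $|I|\log K\lesssim1$ and $u$ has $x$-frequencies $O(K)$, then (T1) gives
$$\|u\|_S\lesssim\|u\|_{Y^0},\qquad\|\nabla u\|_S+\Big(\sum_NN^r\|P_Nu\|_S^r\Big)^{1/r}\lesssim\|u\|_{Y^1}.\tag{2.5}$$
By (2.4), on such intervals
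$$\|\mathcal DP_{\le K}G\|_{Y^0}\lesssim\|G\|_{S'},\qquad\|\mathcal DP_{\le K}G\|_{Y^1}\lesssim\|G\|_{S'}+\|\nabla G\|_{S'}.\tag{2.6}$$

## 3. The endpoint mixed-norm estimate

The first lemma improves the bound $\rho^{1/2}$ that follows from (2.2).

**Lemma 3.1.** If $f$ has frequency $O(N)$, $1\le\rho\le N^{1/2}$ and $|J|=\rho N^{-2}$, then
$$\|e^{it\Delta}f\|_{L^2(J\times B;L^\infty_y)}\lesssim\rho^{2/5}\|f\|_2.$$

*Proof.* First let $f\in L^2(\mathbb R^d)$ have Fourier support in $\{|\xi|\le\mu\}$. Let $|J|=R\mu^{-2}$ with $R\ge1$, and let $D$ be a ball of radius $O(R/\mu)$. We claim that
$$\|1_De^{it\Delta}f\|_{L^2(J\times\mathbb R^n;L^\infty_y)}\lesssim R^{1/3}\|f\|_2.\tag{3.1}$$
By scaling, take $\mu=1$. Above each lattice unit cube in $(t,x)$, select one lattice cube in $(t,x,y)$ on which the supremum is attained. Since $(t,x)$ has dimension $d-1$, the selected cubes satisfy the hypothesis of (T3). On each of them, Sobolev's inequality bounds the supremum by the $L^2$ norms of finitely many derivatives. These derivatives are again free waves with the same Fourier support, so (T3) gives (3.1).

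Now let $u=e^{it\Delta}f$ on $X$, with $\|f\|_2=1$, and put $\ell=\rho/N$. Take a boundedly overlapping partition of unity $\theta_i$ at scale $\ell$, subordinate to product charts. After a linear change of the $y$-coordinates, the metric is Euclidean at one point of $\operatorname{supp}\theta_i$. Let $v_i=\theta_iu$ and $G_i=(i\partial_t+\Delta_{\mathbb R^d})v_i$. Since the metric is Lipschitz,
$$|G_i|\lesssim\big(\ell|\partial^2u|+\ell^{-1}|\partial u|+\ell^{-2}|u|\big)1_{\operatorname{supp}\theta_i}.$$
Therefore
$$\Big(\sum_i\|G_i(t)\|_2^2\Big)^{1/2}\lesssim\rho N+N^2/\rho\lesssim|J|^{-1}.$$

Split $v_i=v_i^{lo}+v_i^{hi}$ at Euclidean frequency $\mu=\rho^{1/10}N$. We only need to estimate these parts on $\operatorname{supp}\theta_i$. By Duhamel's formula and (3.1) with $R=\rho^{6/5}$, the low parts contribute $O(\rho^{2/5})$ after square summation in $i$.

For the high parts, Agmon's inequality gives $\|v_i^{hi}\|_{L^2_xL^\infty_y}\lesssim\mu^{-1}\|\partial^2v_i\|_2$. They contribute $O(|J|^{1/2}N^2/\mu)=O(\rho^{2/5})$. We conclude because $\|u\|_{L^\infty_y}^2\lesssim\sum_i\|v_i\|_{L^\infty_y}^2$. ∎

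An *$N$-wave* is a free wave $u$ on $X$ with frequency $\le2N$ and $L^2$ norm at most $1/N$. For an $N$-wave, write $a(t,x)=\|u(t,x,\cdot)\|_{L^\infty_y}$. If $|I|\log(2N)\lesssim1$, then $\|a\|_{L^r(I\times B)}\lesssim1$ by (2.2) and (2.5).

**Lemma 3.2.** Let $u$ be an $N$-wave, $|I|\log(2N)\lesssim1$ and $1\le L\le N$. Suppose $\|g\|_{L^2(B)}\le1$ and $\hat g$ is supported in a box inside $[-2N,2N]^n$ with sides at most $4L$. Then
$$\int_{I\times B}|e^{it\Delta}g|^{r-2}a^2\lesssim(L/N)^{1/10}.$$

*Proof.* Let $\rho=(N/L)^{1/2}$. Enlarge $I$ to a union of consecutive intervals $J$ of length $\rho N^{-2}$; the condition on $|I|$ persists. Choose $\xi_0\in\operatorname{supp}\hat g$ and set
$$W=\big(e^{-i\xi_0\cdot x+it|\xi_0|^2}e^{it\Delta}g\big)^\nu.$$
On the support of $\hat g$ we have $|\xi-\xi_0|\lesssim L$ and $\big||\xi|^2-|\xi_0|^2\big|\lesssim LN$. So (T1) gives, with norms in $L^{r/\nu}(I\times B)$,
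$$\|W\|\lesssim1,\qquad\|\nabla W\|\lesssim L,\qquad\|\partial_tW\|+\|\Delta W\|\lesssim LN.$$
Put $v=Wu$ and
$$G=(i\partial_t+\Delta)v=(i\partial_tW+\Delta W)u+2\nabla W\cdot\nabla_xu.$$
Both have frequency $O(N)$. Since $(\nu+1)/r=1/2$, (2.5) gives $\|v\|_{L^2(I\times X)}\lesssim1/N$ and $\|G\|_{L^2(I\times X)}\lesssim L$.

Apply Duhamel's formula from a time in $J$, use Lemma 3.1, and average over that time:
$$\|v\|_{L^2(J\times B;L^\infty_y)}\lesssim\rho^{2/5}\big(|J|^{-1/2}\|v\|_{L^2(J\times X)}+|J|^{1/2}\|G\|_{L^2(J\times X)}\big).$$
Square summation over $J$ gives $\|Wa\|_2\lesssim\rho^{2/5}(\rho^{-1/2}+\rho^{1/2}L/N)\lesssim\rho^{-1/10}$. ∎

**Lemma 3.3.** For every $\varepsilon>0$ there are $\delta,\tau>0$ such that every $N$-wave satisfies
$$\|\min(a,\delta N^{n/2})\|_{L^r(I\times B)}\le\varepsilon\quad\text{whenever }|I|\log(2N)\le\tau.$$

*Proof.* First let $B=\mathbb R^n$ or $\mathbb T^2$. Put $\omega=\min(a,\delta N^{n/2})$ and define a seminorm by
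$$[g]^2=\int_{I\times B}\omega^{r-2}|e^{it\Delta}g|^2.$$
Then $[g]\lesssim\|e^{it\Delta}g\|_r$. Using (2.2) and expanding $u$ in eigenfunctions of $M$, we get $\int\omega^r\lesssim\sup[g]^2$. The supremum is over $\|g\|_2\le1$ with $\operatorname{supp}\hat g\subset[-2N,2N]^n$.

Apply (T2) repeatedly, each time subtracting the orthogonal projection onto the bubble found. Each step lowers $\|g\|_2^2$ by at least $c\kappa^2$. Thus $g$ is a combination of $O_\varepsilon(1)$ bubbles with coefficients $O_\varepsilon(1)$, plus a remainder of seminorm $O(\varepsilon)$. It suffices to show that $[\beta]\to0$ uniformly over these bubbles as $\delta,\tau\to0$.

Any set of times $T$ contributes $O(\delta^{r-2}N^2|T|)$ to $[\beta]^2$. Fix a small $\sigma>0$, and let $L$ be the size of $\beta$.

* If $\sigma N<2$, then $[\beta]^2\lesssim\delta^{r-2}\sigma^{-2}$.
* If $\sigma N\ge2$ and $L\le\sigma N$, Lemma 3.2 gives $[\beta]^2\lesssim\sigma^{1/20}$. For $r=6$ we use $\int a^4|h|^2\le(\int a^2|h|^4)^{1/2}(\int a^6)^{1/2}$.
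* If $L>\sigma N\ge2$, then $e^{it\Delta}\beta$ is a box projection of a translated Galilean transform of $L^{-n/2}\Gamma_L(t-t_0)$. Box projections are uniformly bounded on $L^r$. So Lemma 2.1 gives
$$[\beta]^2\lesssim(R^{-1}+\tau)^{2/r}+\delta^{r-2}R^3\sigma^{-2}.$$

Choose $\sigma$ and $1/R$ small, and then $\tau$ and $\delta$ small.

Now let $B=\mathbb R\times\mathbb T$. For $\alpha\in[0,1]$ put
$$u^\alpha(t,x,y)=\sum_{j\in\mathbb Z}e^{-i\alpha(x_1+2\pi j)}u(t,x+2\pi je_1,y).$$
Up to a phase and a translation by $2\alpha te_1$, this is a free wave on $\mathbb T^2\times M$ of frequency $\le4N$. The numbers $m_\alpha=N\|u^\alpha(0)\|_2$ satisfy $\int m_\alpha^2\,d\alpha\le1$. Let $a^\alpha=\|u^\alpha\|_{L^\infty_y}$. Fourier inversion, Parseval's identity and (2.2) give
$$\sup_ja(t,x+2\pi je_1)\le\bar a:=\int a^\alpha d\alpha,\qquad\sum_ja(t,x+2\pi je_1)^2\lesssim\bar b^2:=N^2\!\int\|u^\alpha\|_{L^2_y}^2d\alpha.$$
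By (T1), $\|\bar b\|_{L^4(I\times\mathbb T^2)}\lesssim1$.

Take $\delta,\tau$ from the torus case, and split $a^\alpha$ according to whether it exceeds $\delta Nm_\alpha$. The lower part has $L^4$ norm $O(\varepsilon m_\alpha)$. The upper part has $L^2$ norm $O(m_\alpha/(\delta N))$, because $\|a^\alpha\|_4\lesssim m_\alpha$. Hence $\|\min(\bar a,\delta'N)\|_4\lesssim\varepsilon+(\delta'/\delta)^{1/2}$. Finally,
$$\int_{I\times B}\min(a,\delta'N)^4\lesssim\|\min(\bar a,\delta'N)\|_4^2\,\|\bar b\|_4^2,$$
which is as small as we wish. ∎

**Proposition 3.4.** Let $u$ have frequency $\le2K$, with $\|u\|_{Y^1(I)}\le1$ and $|I|\log K\le1$.

(a) $\|u\|_{Z(I)}\lesssim1$.

(b) For every $\varepsilon>0$ there are $\tau,c>0$, depending only on $\varepsilon$, with the following property. If $|I|\log K\le\tau$ and $\|u\|_{Z(I)}\ge\varepsilon$, then for some $N\le2K$,
$$\|P_Nu\|_{Z(I)}\ge c\qquad\text{and}\qquad\|P_Nu\|_{L^\infty(I\times X)}\ge cN^{n/2}.$$

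*Proof.* Put $a_N=\|P_Nu\|_{L^\infty_y}$. Suppose first that $u$ is a free wave, and let $c_N=N\|P_Nu(0)\|_2$. For $L\le N$, (2.2) gives $a_L^2\lesssim\sum_j|e^{it\Delta}g_j|^2$, where $\sum\|g_j\|_2^2=c_L^2$ and $\operatorname{supp}\hat g_j\subset[-2L,2L]^n$. By Lemma 3.2 and Minkowski's inequality,
$$\int a_L^{r-2}a_N^2\lesssim(L/N)^{1/10}c_L^{r-2}c_N^2.$$
Together with $\|a_N\|_r\lesssim c_N$ and Hölder's inequality, this gives $\|a_La_N\|_{r/2}\lesssim(L/N)^{1/40}c_Lc_N$. Expanding the $r$-th power,
$$\Big\|\sum_Na_N\Big\|_r^r\lesssim\sum_{N_1\le\dots\le N_r}(N_1/N_r)^{1/40}c_{N_1}\cdots c_{N_r}\lesssim\sum_Nc_N^r.\tag{3.2}$$
The same holds with $N$ restricted to any set. Since $\ell^2\subset\ell^r$, the step decomposition proves (a).

For (b), truncate the step decomposition. This writes $u$ as a sum of $O_\varepsilon(1)$ bounded free waves restricted to intervals, plus a remainder for which $\|\sum a_N\|_r\le\varepsilon/4$.

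For each of these waves, at most $O(\lambda^{-2})$ of the $c_N$ exceed $\lambda$, and the others have $\ell^r$ norm $O(\lambda^{1-2/r})$. By (3.2), all frequencies outside a set of cardinality $O_\varepsilon(1)$ together contribute at most $\varepsilon/2$ to $\|u\|_Z$. Hence $\|a_N\|_r\ge c_0(\varepsilon)$ for some $N$.

Truncate the decomposition again, now with remainder at most $c_0/4$. The function $s\mapsto\min(s,\delta N^{n/2})$ is subadditive. So Lemma 3.3 gives $\|\min(a_N,\delta N^{n/2})\|_r<c_0$ for suitable $\delta,\tau$. Therefore $a_N>\delta N^{n/2}$ somewhere. ∎

## 4. The large-data a priori bound

By a *solution* on $I_0$ we mean a weakly continuous $u:I_0\to H^1$ that satisfies (1.1) in $H^{-1}$. Such a function is continuous in $L^2$. Define
$$A_u(\tau)=\sup\big\{\|P_{\le K}u\|_{Y^1(I)}:\ K\ge2,\ I\subset I_0,\ |I|\log K\le\tau\big\}.$$
Note that $A_u(2\tau)\le2A_u(\tau)$. **The class $\mathcal X$** consists of the solutions for which $A_u(1)$ is finite on every compact time interval.

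Suppose $|I|\log K\le\tau\le1$ and $A_u(\tau)\le A$. For $N\ge K$, subdividing $I$ and using (2.5) and Proposition 3.4(a) gives
$$\|P_{\le N}u\|_{Y^1(I)}+\|P_{\le N}u\|_{Z(I)}+N\|P_Nu\|_{S(I)}\lesssim A\frac{\log N}{\log K}.\tag{4.1}$$
Telescoping $F(P_{\le N}u)-F(P_{\le N/2}u)$, we obtain for dyadic $K'\ge K$
$$\|F(u)-F(P_{\le K'}u)\|_{S'(I)}\lesssim_A\sum_{N>K'}\Big(\frac{\log N}{\log K}\Big)^{p-1}\|P_Nu\|_{S(I)}.\tag{4.2}$$

**Proposition 4.1.** If $u\in C(I_0;H^2)$ is a solution on a compact interval and $\sup\|u(t)\|_{H^1}\le E$, then $A_u(1)\le C(E)$.

*Proof.* It suffices to find $A_0$ and $\tau>0$, depending only on $E$, with $A_u(\tau)\le A_0$. We will choose $A_0>2E$ in Step 2. Suppose that no $\tau$ works. Then there are solutions $u_k$ and numbers $\tau_k\to0$ with $A_{u_k}(\tau_k)>A_0$.

We pass to subsequences freely and sometimes omit the index $k$. Constants written $c$ or $C$ may depend on $E$ but not on $A_0$.

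**Step 1: frequency truncation.** Since $F(u_k)\in C_tH^1$, we have $\limsup_{\tau\to0}A_{u_k}(\tau)\le E$. Halving $\tau_k$ repeatedly, we may assume
$$A_0<A_{u_k}(\tau_k)\le2A_0.$$
Choose $I_k$ and $K_k$ with $|I_k|\log K_k\le\tau_k$ and $\|P_{\le K_k}u_k\|_{Y^1(I_k)}>A_0$. Translate time so that $\inf I_k=0$. Because $\|P_{\le K}F(u)\|_{H^1}\le CK^2$ and $|I_k|\to0$, we must have $K_k\to\infty$.

Let $b_N=N\|P_Nu\|_{S(I)}$. By (2.5) and (4.1), $\sum_{N\le K^4}b_N^r\lesssim A_0^r$. Young's inequality and the pigeonhole principle give a dyadic $K'\in[K^2,K^3]$ with
$$\sum_{N\le K^4}\min(N/K',K'/N)\,b_N\lesssim A_0(\log K)^{-1/r}\to0.\tag{4.3}$$
Put $w=P_{\le K'}u$. Then $|I|\log K'\to0$ and $A_0<\|w\|_{Y^1(I)}\le6A_0$. In (4.2), use (4.3) for $N\le K^4$ and (4.1) for $N>K^4$. This gives
$$(i\partial_t+\Delta)w=P_{\le K'}\big(F(w)+e\big),\qquad K'\|e\|_{S'(I)}\to0.\tag{4.4}$$
By (2.6), $\|\mathcal DP_{\le K'}e\|_{Y^1}\to0$.

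**Step 2: bubbles.** Fix a small $\eta>0$ depending only on $X$. Divide $I$ into consecutive intervals $I^1,\dots,I^{m+1}$, with $\|w\|_{Z(I^j)}=\eta$ for $j\le m$ and $\|w\|_{Z(I^{m+1})}\le\eta$. We may assume that $m$ does not depend on $k$. By (1.2), (2.5), (2.6) and (4.4),
$$\|w\|_{Y^1(I^j)}\le E+O(\eta^{p-1})\|w\|_{Y^1(I^j)}+o(1).$$
So $\|w\|_{Y^1(I^j)}\le3E$, and $A_0<3E(m+1)$. We will show that $m\le m_0(E)$, with $m_0$ independent of $A_0$. The choice $A_0=3E(m_0+1)$ then gives a contradiction.

For $j\le m$, Proposition 3.4(b) gives $N=N^j\le2K'$ and $(t^j,z^j)\in I^j\times X$ with
$$\|P_Nw\|_{Z(I^j)}\ge c,\qquad|P_Nw(t^j,z^j)|\ge cN^{n/2}.$$
By (2.3), $|I^j|\ge cN^{-2}$, so $N\to\infty$. By (2.1) and (2.2), $b_N\ge c$. Hence (4.3) forces $N/K'\to0$.

Since $\|\partial_tu\|_{H^{-1}}\le C$, we have $|\partial_tP_Nw|\le CN^{2+n/2}$. Thus $|P_Nw(t,z^j)|\ge cN^{n/2}$ on an interval $T^j\subset I^j$ of length $cN^{-2}$ containing $t^j$. Writing $\mathcal B$ for balls, (2.1) gives
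$$|P_Nw(t,z^j)|\lesssim N^{d/2}\|w(t)\|_{L^2(\mathcal B(z^j,R/N))}+R^{-1}N^{n/2}\|w(t)\|_r.$$
Taking $R$ large in terms of $E$, we obtain
$$\|w(t)\|_{L^2(\mathcal B(z^j,C/N^j))}\ge c/N^j\qquad(t\in T^j).\tag{4.5}$$

**Step 3: Euclidean limits.** Fix $j$, and call the sequence $(t_k,z_k,N_k)=(t^j_k,z^j_k,N^j_k)$ a *frame*. We may assume that the $M$-component of $z_k$ converges. Use coordinates in which the metric is Euclidean at the limit point, and define
$$U_k(s,\zeta)=N_k^{-n/2}w_k(t_k+sN_k^{-2},\,z_k+\zeta/N_k).$$
The intervals $N_k^2(I_k-t_k)$ converge to a nondegenerate closed interval $\mathcal I\ni0$. Denote its left endpoint by $s_-\in[-\infty,0]$. Extend $U_k$ constantly in time beyond its interval.

The $U_k$ are bounded in $L^\infty H^1_{loc}$, and $\partial_sU_k$ is bounded in $L^\infty H^{-1}_{loc}$. So $U_k\to U$ in $C_{loc}L^2_{loc}$, where $U$ is weakly continuous in $\dot H^1$ with norm at most $E$. The rescalings of $u_k$ have the same limit, because $\|u_k-w_k\|_2\le E/K'=o(1/N_k)$. The rescaled metrics converge locally uniformly to the Euclidean metric, and $p<r$. Hence $U$ solves the Euclidean equation on $\mathcal I$ in the sense of distributions.

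The norms $\|w\|_Z$ and $\|\nabla w\|_S$ are scale-invariant and bounded, so they are finite for $U$. By (1.2), $\nabla F(U)\in L^{r'}_{t,x}L^2_y$, which is a dual Strichartz space [KLS]. Duhamel's formula, the Christ–Kiselev lemma and Sobolev embedding give $U\in C\dot H^1\cap L^{q_*}$. Thus $U$ is the solution of (T4), and
$$\|U\|_{L^{q_*}(\mathcal I\times\mathbb R^d)}\le C.\tag{4.6}$$
By (4.5), $U$ has energy at least $c$. Conservation of energy and Sobolev's inequality give $\|U(s)\|_{\dot H^1}\ge c$ for all $s$. Therefore
$$U_-:=\lim_{s\downarrow s_-}e^{-is\Delta}U(s)\quad\text{satisfies}\quad\|U_-\|_{\dot H^1}\ge c.\tag{4.7}$$

**Step 4: each bubble is visible at time $0$.** For $\phi\in C_c^\infty(\mathbb R^d)$, set
$$\phi_k(z_k+\zeta/N_k)=N_k^{n/2}\phi(\zeta),\qquad v_k(t)=e^{i(t-t_k)\Delta}\phi_k.$$
Then $\|\phi_k\|_{H^1}\to\|\phi\|_{\dot H^1}$ and $\|\phi_k\|_{H^2}\lesssim_\phi N_k$. We claim that
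$$\langle w_k(0),v_k(0)\rangle_{H^1}\to\langle U_-,\phi\rangle_{\dot H^1}.\tag{4.8}$$

The compactness argument of Step 3 shows that the rescalings of $v_k$ converge weakly to $e^{is\Delta}\phi$. Let $s_k\to s$ and $\psi\in C_c^\infty$. Expanding the square and using conservation of the $H^1$ norm gives
$$\|v_k(t_k+s_kN_k^{-2})-\psi_k\|_{H^1}\to\|e^{is\Delta}\phi-\psi\|_{\dot H^1}.$$
Approximate $e^{is\Delta}\phi$ by $\psi$. If $t_k+s_kN_k^{-2}\in I_k$, we obtain
$$\langle w_k,v_k\rangle_{H^1}(t_k+s_kN_k^{-2})\to\langle e^{-is\Delta}U(s),\phi\rangle_{\dot H^1}.\tag{4.9}$$
This proves (4.8) when $s_-$ is finite.

Suppose $s_-=-\infty$, and let $J_k=[0,t_k-TN_k^{-2}]$ with $T$ large. By (4.4) and (1.2), the change of $\langle w_k,v_k\rangle_{H^1}$ across $J_k$ is
$$\lesssim_{A_0,\phi}\|P_{\le K'}v_k\|_{S(J_k)}+\|\nabla P_{\le K'}v_k\|_{S(J_k)}+o(1).$$
Fix $R\ge2$ and let $L=RN_k$, so that $L\le K'$ for large $k$. By (2.5), replacing $P_{\le K'}$ with $\Pi_L$ costs $O_\phi(1/R)$.

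The $L^1_xL^2_y$ norms of $\phi_k$ and $\nabla\phi_k$ are $O_\phi(N_k^{-n/2})$. By Young's inequality,
$$\|\Pi_Lv_k(t)\|_{L^r_xL^2_y}+\|\nabla\Pi_Lv_k(t)\|_{L^r_xL^2_y}\lesssim_\phi N_k^{-n/2}\|\Gamma_L(t-t_k)\|_r.$$
Since $|I_k|\to0$, the set $J_k-t_k$ misses $\mathfrak M_{T,L}$ for large $k$. Also $|I_k|\log L\to0$. By Lemma 2.1, the upper limit of the change is $O_{A_0,\phi}(R^{-1}+R^{n/2}T^{-1/r})$. Use (4.9) with $s=-T$, then let $T\to\infty$, and finally $R\to\infty$. This proves (4.8).

**Step 5: counting.** Call two frames *equivalent* if
$$|\log(N_k/N_k')|+N_k^2|t_k-t_k'|+N_k\operatorname{dist}(z_k,z_k')$$
is bounded. We may assume that, for every pair of frames, each of the three terms converges in $[0,\infty]$.

*Each class contains at most $C$ indices.* Rescale by one frame of the class, with limit $U$. For each $j$ in the class, the cylinder in (4.5) converges to a cylinder $\mathcal C^j$. If $\mu$ is the limiting ratio of the frequencies, then $|\mathcal C^j|\le C\mu^{-d-2}$ and $\|U\|_{L^2(\mathcal C^j)}\ge c\mu^{-2}$. Since $(d+2)(\frac12-\frac1{q_*})=2$, Hölder's inequality gives $\|U\|_{L^{q_*}(\mathcal C^j)}\ge c$. The time intervals of these cylinders have disjoint interiors, so (4.6) bounds their number.

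*There are at most $C$ classes.* We first show that test waves from inequivalent frames satisfy $\langle v_k(0),v_k'(0)\rangle_{H^1}\to0$. Assume $N_k\le N_k'$. The pairing equals $\langle e^{ih_k\Delta}f_k,f_k'\rangle_{L^2}$, where
$$h_k=t_k'-t_k\to0,\qquad f_k=N_k^{-1}\Lambda^2\phi_k,\qquad f_k'=N_k\phi_k'.$$
Here $\|f_k\|_2\lesssim1$ and $\|f_k'\|_2\lesssim N_k/N_k'$. So we may assume $N_k\sim N_k'$. Both functions are then supported in balls of radius $O(1/N_k)$.

If $N_k^2|h_k|\to\infty$, insert $\Pi_{RN_k}$ at a cost of $O(1/R)$. The remaining pairing is $O(N_k^{-n}\|\Gamma_{RN_k}(h_k)\|_\infty)$. For fixed $R$, this tends to $0$ by Lemma 2.1.

Otherwise $N_k^2|h_k|$ is bounded and $N_kD_k\to\infty$, where $D_k=\operatorname{dist}(z_k,z_k')$. Take $0\le\theta\le1$ with $\theta=1$ on $\operatorname{supp}f_k$, $\theta=0$ on $\operatorname{supp}f_k'$, and $|\nabla\theta|\lesssim1/D_k$. Local conservation of mass gives
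$$\int\theta\,|e^{-ih_k\Delta}f_k'|^2\lesssim|h_k|N_k/D_k\to0.$$
This proves the asymptotic orthogonality.

Now choose one frame from each class. By (4.7) and (4.8), we can choose test functions such that the corresponding $v_k(0)$ are asymptotically orthonormal in $H^1$ and $|\langle w_k(0),v_k(0)\rangle_{H^1}|\ge c$. Since $\|w_k(0)\|_{H^1}\le E$, Bessel's inequality bounds the number of classes by $E^2/c^2$.

Thus $m\le m_0(E)$, as required. ∎

## 5. Proof of Theorem 1.1

### Local solutions in $H^2$

We have the standard estimate $\|F(u)\|_{H^2}\lesssim\|u\|_\infty^{p-1}\|u\|_{H^2}$. If $d=3$, then $H^2\subset L^\infty$. If $d=4$, (2.2) and Lemma 3.1 with $\rho=N^{1/2}$ give, for $|I|\le1$,
$$\|e^{it\Delta}P_Nf\|_{L^2(I;L^\infty)}\lesssim\min(|I|^{1/2},N^{-1/20})\|f\|_{H^2}.$$
Hence $\|e^{it\Delta}f\|_{L^2(I;L^\infty)}\lesssim|I|^{1/4}\|f\|_{H^2}$.

In both cases, we apply the contraction principle in $L^\infty H^2\cap L^{p-1}L^\infty$ with the $L^\infty L^2$ metric, as in [BGT]. This gives a solution $u\in CH^2\cap C^1L^2\cap L^{p-1}L^\infty$, for a time depending only on $\|u_0\|_{H^2}$. It conserves mass and energy, so its $H^1$ norm is at most $E=E(\|u_0\|_{H^1})$.

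### Global solutions in $H^2$

We claim that for $|I|\log K\le1$,
$$\big\||u|^\nu v\big\|_{L^2(I\times X)}\lesssim\big(\|P_{\le K}u\|_{Z}+K^{-1/2}\|u\|_{L^\infty H^2}\big)^\nu\|v\|_{Y^0}.\tag{5.1}$$
Let $f$ have frequency $\le2N$, with $N\ge K$. Split $v=\sum v_Q$ into $x$-frequency cubes of side $N$. Almost orthogonality in $x$ and Hölder's inequality give
$$\|f^\nu v\|_2\lesssim\|f\|_Z^\nu\Big\|\Big(\sum_Q|v_Q|^2\Big)^{1/2}\Big\|_S\lesssim\Big(\frac{\log N}{\log K}\Big)^{1/r}\|f\|_Z^\nu\|v\|_{Y^0}.$$
The last inequality holds for free waves by (T1) and Minkowski's inequality, and it transfers to $Y^0$.

The map $f\mapsto\|f^\nu v\|_2^{1/\nu}$ is a seminorm. Also $\|P_Nu\|_Z\lesssim N^{-1/2}\|u\|_{L^\infty H^2}$ by (2.3). Summing over $u=P_{\le K}u+\sum_{N>K}P_Nu$ proves (5.1).

The function $v=\partial_tu$ solves a Schrödinger equation with forcing $O(|u|^{2\nu}|v|)\in L^1L^2$. In particular $v\in Y^0$. Suppose the bracket in (5.1) is at most $2\eta$ on an interval, where $\eta$ is a small constant. Applying (5.1) to $v$ and to the test function in (2.4), we see that $\|v\|_2$ at most doubles on that interval.

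Let $h(t)=2+\|u(t)\|_2+\|\partial_tu(t)\|_2$. Since $\operatorname{Re}\langle-\Delta u,F(u)\rangle\ge0$, we have $\|u(t)\|_{H^2}\le h(t)$. By Propositions 4.1 and 3.4(a), any interval of length at most $1/\log K$ in the lifespan splits into $m=m(E)$ pieces on which $\|P_{\le K}u\|_Z\le\eta$.

Given $t_0$, take the least $K$ with $K^{1/2}\ge2^{m+1}h(t_0)/\eta$. Within time $1/\log K$ of $t_0$, the bound $h\le2^{m+1}h(t_0)$ improves to $h\le2^mh(t_0)$. By continuity,
$$h(t)\le2^mh(t_0)\qquad\text{for }|t-t_0|\le c(E)/\log h(t_0).$$
The series $\sum_j(\log h(0)+jm)^{-1}$ diverges. So the solution is global, and $\log h(t)\le Ce^{C|t|}\log h(0)$.

For smooth metrics, higher regularity follows from $\|F(u)\|_{H^s}\lesssim\|u\|_\infty^{p-1}\|u\|_{H^s}$ and Gronwall's inequality. This proves part 2.

### Uniqueness and stability

We use an argument of Yudovich type. Let $u,\tilde u$ be solutions with $A_u(1),A_{\tilde u}(1)\le A$, and put $v=P_{\le K}(u-\tilde u)$. If $|I|\log K\le1$, then (4.1) and (4.2) give
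$$(i\partial_t+\Delta)v=P_{\le K}\big(F(P_{\le K}u)-F(P_{\le K}\tilde u)+e\big),\qquad\|e\|_{S'(I)}\lesssim_AK^{-1}.$$
Split $I$ into $O_A(1)$ pieces on which $P_{\le K}u$ and $P_{\le K}\tilde u$ are small in $Z$. Then (2.5) and (2.6) give
$$\sup_I\|v\|_2\lesssim_A\|v(\inf I)\|_2+K^{-1}.$$
Iterate this $O(1+|t|\log K)$ times. Adding the high frequencies, which are $O(A/K)$ in $L^2$, we get
$$\|u(t)-\tilde u(t)\|_2\lesssim_AK^{C_A|t|}\big(\|u(0)-\tilde u(0)\|_2+K^{-1}\big).$$
Optimizing in $K$,
$$\|u(t)-\tilde u(t)\|_2\lesssim_A\|u(0)-\tilde u(0)\|_2^{1/2}\qquad\text{for }|t|\le1/(2C_A).\tag{5.2}$$
Iterating (5.2) proves uniqueness in $\mathcal X$.

### Existence and continuity in $H^1$

Given $u_0\in H^1$, let $u^N$ be the global $H^2$ solution with datum $P_{\le N}u_0$. By Proposition 4.1, the numbers $A_{u^N}(1)$ are bounded in terms of $\|u_0\|_{H^1}$. By (5.2), $u^N$ converges in $C_{loc}(\mathbb R;L^2)$. The limit $u$ is a solution, and by lower semicontinuity it obeys the same bound. So $u\in\mathcal X$.

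Mass is conserved, and the energy of $u(t)$ is at most that of $u_0$. By uniqueness, $u$ is also the solution constructed from the datum $u(t)$. This gives the reverse inequality, so energy is conserved.

Let $(t_k,u_{0,k})\to(t,u_0)$ in $\mathbb R\times H^1$. By (5.2), $u_k(t_k)\to u(t)$ in $L^2$, and hence weakly in $H^1$. The energies converge, and both terms of the energy are weakly lower semicontinuous. Therefore $\|\nabla u_k(t_k)\|_2\to\|\nabla u(t)\|_2$, and the convergence is strong in $H^1$. This proves part 1.

### Lipschitz dependence

If $B\ne\mathbb T^2$, then (T1) holds on unit intervals with no frequency restriction. The same proofs give (2.5), (2.6) and Proposition 3.4(a) with no frequency restriction. Hence
$$\|\mathcal DF(u)\|_{Y^1}\lesssim\|u\|_Z^{p-1}\|u\|_{Y^1},$$
$$\|\mathcal D(F(u)-F(v))\|_{Y^1}\lesssim(\|u\|_Z+\|v\|_Z)^{p-2}(\|u\|_{Y^1}+\|v\|_{Y^1})\|u-v\|_{Y^1}.$$
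Suppose $\|u_0\|_{H^1}\le E$ and $\|e^{it\Delta}u_0\|_{Z(I)}\le\eta(E)$, with $\eta(E)$ small. Then the Duhamel map is a contraction on $\{\|u\|_{Y^1}\le2E,\ \|u\|_Z\le2\eta\}$. Its fixed point lies in $\mathcal X$ and is a Lipschitz function of $u_0$.

The length of $I$ can be chosen uniformly on a neighbourhood of any compact subset of $H^1$. By part 1, $u([-T,T])$ is compact. Iterating finitely many times proves part 3. ∎
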